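# Quasi-isometry of finitely generated solvable groups is a universal $K_\sigma$ equivalence relation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Simon Thomas's conjecture that quasi-isometry of finitely generated groups is a universal $K_\sigma$ equivalence relation. Universality holds already for solvable groups of derived length at most $5$. In particular, these groups cannot be classified up to quasi-isometry by countable structures. The construction adapts a device that Salo used to encode sets of integers in the word problems of torsion groups.

## 1. Introduction

Let $\mathcal G$ be the Polish space of marked finitely generated groups. A family of groups marked by a fixed number of generators is continuous if, for every word in the generators, the set of parameters for which the word is trivial is clopen.

An equivalence relation $E$ is *Borel reducible* to $F$ if there is a Borel map $\theta$ with $x\,E\,y\iff\theta(x)\,F\,\theta(y)$. A relation is $K_\sigma$ if it is a countable union of compact sets. A $K_\sigma$ equivalence relation is *universal* if every $K_\sigma$ equivalence relation on a Polish space is Borel reducible to it. Put
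$$X=\prod_{n\ge1}\{0,1,\dots,n\},\qquad x\sim y\iff\sup_n|x_n-y_n|<\infty .$$
Rosendal [R] proved that $\sim$ is a universal $K_\sigma$ equivalence relation.

### Previous results

Grigorchuk [Gr] and Bowditch [Bo] constructed continuum many quasi-isometry classes of finitely generated groups. Thomas [T1] proved that quasi-isometry on $\mathcal G$ is $K_\sigma$ and is not smooth, so that eventual equality $E_0$ of binary sequences reduces to it. He also proved that quasi-isometry of connected $4$-regular graphs is universal. He made the following conjecture [T1, T2].

**Conjecture (Thomas).** Quasi-isometry on $\mathcal G$ is a universal $K_\sigma$ equivalence relation.

Cornulier and Tessera [CT] later found continuum many quasi-isometry classes of solvable groups, and Minasyan, Osin and Witzel [MOW] did so for centre-by-metabelian groups. To my knowledge, $E_0$ has remained the best lower bound for quasi-isometry, even on all of $\mathcal G$. This is weaker than what is known for isomorphism on $\mathcal G$, which is a universal countable Borel equivalence relation [TV].

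### New results

A map between finitely generated groups is *$C$-regular* if it is $C$-Lipschitz and each fibre has at most $C$ points. It is *regular* if it is $C$-regular for some positive integer $C$. Quasi-isometries and coarse embeddings are regular.

**Theorem 1.** *There is a continuous family $(G_z)_{z\in X}$ of groups marked by $13$ generators with the following properties. Each $G_z$ is solvable of derived length at most $5$, and has a normal locally finite $2$-subgroup with quotient $\mathbb Z^2$. For $z,z'\in X$ the following are equivalent:*

1. *$z\sim z'$;*
2. *$G_z$ and $G_{z'}$ are bi-Lipschitz equivalent;*
3. *$G_z$ and $G_{z'}$ are quasi-isometric;*
4. *there is a regular map $G_z\to G_{z'}$.*

**Corollary 2.** *Thomas's conjecture is true. Moreover:*

* *Quasi-isometry remains a universal $K_\sigma$ equivalence relation on the closed set of solvable groups of derived length at most $5$.*
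* *This restricted relation is not Borel reducible to the orbit relation of any Borel action of a Polish group. In particular, it is not classifiable by countable structures, and it is strictly more complex than isomorphism on $\mathcal G$.*
* *Every $K_\sigma$ equivalence relation is also Borel reducible to bi-Lipschitz equivalence, and to mutual coarse embeddability, of these groups.*

*Proof.* Universality and the last item follow from Theorem 1, Rosendal's theorem and the fact that quasi-isometry is $K_\sigma$. By Kechris and Louveau [KL, Theorem 4.2], the relation $\sim$ does not reduce to the orbit relation of a Polish group action; see [OO, §2.1] for this formulation. Finally, isomorphism on $\mathcal G$ is $K_\sigma$ [T1]. It is also a countable Borel equivalence relation, hence the orbit relation of a countable group. ∎

### Method and credit

Salo [S] constructs groups acting on configurations with at most two marked points. Two operations with values in a nonabelian group, performed at different places, can fail to commute only if some allowed configuration marks both places. The group therefore remembers the set of allowed pairs. Salo uses this to prescribe the word problem. We use it with very large dihedral groups to prescribe the scales at which very large finite subgroups appear. Related constructions go back to Hall [H], and dihedral groups are used similarly in the diagonal products of Brieussel and Zheng [BZ].

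The main difficulty is to produce enough quasi-isometries, because all the parameters $x_n$ must be able to change at once. Section 2, the main new ingredient, constructs invariant families of finite sets in a metabelian group that can all be moved simultaneously by one bi-Lipschitz shear. Section 3 encodes these families in groups. Section 4 shows that the groups remember the parameters.

Three further ideas are borrowed:

* Shearing along a central direction is familiar from Gersten's work on central extensions [Ge].
* Lifting bi-Lipschitz maps from a base group follows Dyubina's argument for wreath products [D].
* Comparing colourings with embedded cubes follows Brodskiy, Dydak and Lang [BDL].

Beyond elementary facts, the proof of Theorem 1 uses only the following case of the Hex theorem.

**Hex theorem** (Gale [Ga]). *If $\{1,\dots,m\}^4$ is coloured with four colours, then some monochromatic sequence, whose consecutive terms differ by at most $1$ in each coordinate, joins two opposite faces.*

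## 2. Patterns in a metabelian group

All intervals below are intervals of integers. Let $L$ be the group of finitely supported functions $\mathbb Z\to\mathbb F_2$, and let $L_I$ be the subgroup of functions supported in $I$. Write $(\tau^pf)(a)=f(a-p)$.

Our base group is $B=(\mathbb F_2^2\wr\mathbb Z)\times\mathbb Z$. Its elements are the quadruples $(f,g,p,v)\in L\times L\times\mathbb Z\times\mathbb Z$, with product
$$(f,g,p,v)(f',g',p',v')=(f+\tau^pf',\ g+\tau^pg',\ p+p',\ v+v').$$
We use five generators. Acting on the right, they add one of the three nonzero vectors of $\mathbb F_2^2$ to $(f(p),g(p))$, add $1$ to $p$, or add $1$ to $v$. Word metrics are left-invariant.

Choose pairwise distinct powers of two
$$d(n,i,t)\qquad(n\ge1,\quad1\le i\le n,\quad0\le t\le n+1).$$
Then choose even positive integers $k_n$ such that
$$k_n\ge2d(n,i,t)\ \text{ for all }i,t,\qquad k_{n+1}\ge6n\,k_n. \tag{1}$$

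**Proposition 3.** *For $n\ge1$ and $0\le j\le n$ there is a nonempty family $\mathcal P_n(j)$ of finite subsets of $B$, invariant under left translation, such that the following hold.*

* **(P1)** *Each member of $\mathcal P_n(j)$ has $4^{4k_n}$ elements. Their $f$-coordinates realize all configurations on some interval of $4k_n$ integers.*
* **(P2)** *Some member of $\mathcal P_n(0)$ lies in the ball of radius $12k_n$ about the identity.*
* **(P3)** *Each member of $\mathcal P_n(j)$ contains two points whose $v$-coordinates differ by at least $k_n\sqrt j$.*
* **(P4)** *If $x,y\in X$ and $|x_n-y_n|\le1$ for all $n$, then some $2$-bi-Lipschitz bijection $\Phi:B\to B$ carries $\mathcal P_n(x_n)$ onto $\mathcal P_n(y_n)$ for every $n$.*

The rest of this section proves the proposition.

### 2.1. Definition of the families

For $1\le i\le n$ and $a\in\mathbb Z$, define a linear map $\lambda_{n,i,a}:L\to\mathbb F_2^{n+1}$ and a character $\chi_{n,i,a}:L\to\{\pm1\}$ by
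$$\lambda_{n,i,a}(f)=\big(f(a)+f(a+d(n,i,t))\big)_{t=1}^{n+1},\qquad \chi_{n,i,a}(g)=(-1)^{g(a)+g(a+d(n,i,0))}.$$
Both read only positions in $[a,a+k_n/2]$.

**Lemma 4.** *Let $S\subseteq\{1,\dots,n\}$, and let $a_i$ $(i\in S)$ be arbitrary integers. Then the map $(\lambda_{n,i,a_i})_{i\in S}:L\to(\mathbb F_2^{n+1})^S$ is surjective.*

*Proof.* Regard each coordinate functional $f(a)+f(a+d)$ as an edge $\{a,a+d\}$ on the vertex set $\mathbb Z$. The lengths of these edges are distinct powers of two. A linear dependence would give a nonempty set of edges in which every vertex has even degree, and hence a cycle. Traversing the cycle would express $0$ as a nonempty signed sum of distinct powers of two, which is impossible. ∎

Fix $n$, write $k=k_n$, and put
$$I=[-4k,0),\quad I_0=[-4k,-5k/2),\quad I_1=[-5k/2,0),\quad J=[-4k,-3k).$$
For $a\in J$, the maps $\lambda_{n,i,a}$ and $\chi_{n,i,a}$ read only positions in $I_0$. Also put
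$$\mu_n=k_n\prod_{\ell=1}^{n-1}\big(1-2^{-\ell-1}\big)\ \ge\ k_n/2 .$$

Let $u:L_I\times L_I\to\mathbb Z$ be a function. For $1\le i\le n$ and $a\in J$, define
$$\hat u_{i,a}(e_0)=\mathop{\mathbb E}_{e_1\in L_{I_1},\ e'\in L_I}\big[u(e_0+e_1,e')\,\chi_{n,i,a}(e')\big]\qquad(e_0\in L_{I_0}),$$
where $\mathbb E$ denotes the uniform average. Call $u$ *$n$-admissible* if, for all such $i$ and $a$, there is an integer-valued function $\alpha_{i,a}$ on $\mathbb F_2^{n+1}$ with
$$\hat u_{i,a}(e_0)=\mu_n\,\alpha_{i,a}\big(\lambda_{n,i,a}(e_0)\big)\qquad\text{for all }e_0\in L_{I_0}. \tag{2}$$
By Lemma 4, each $\alpha_{i,a}$ is uniquely determined by $u$. Define the *parity* $\pi_n(u)\in\mathbb F_2^n$ by
$$\pi_n(u)_i=\sum_{a\in J}\ \sum_{\xi\in\mathbb F_2^{n+1}}\alpha_{i,a}(\xi)\pmod2 .$$
The $n$-admissible functions form an additive group, and $\pi_n$ is a homomorphism.

Let $\varepsilon_1,\dots,\varepsilon_n$ be the standard basis of $\mathbb F_2^n$. Put
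$$P_u=\{(e,e',0,u(e,e')):e,e'\in L_I\}\subset B,$$
$$\mathcal P_n(j)=\{bP_u:\ b\in B,\ u\text{ is $n$-admissible},\ \pi_n(u)=\varepsilon_1+\dots+\varepsilon_j\}.$$

Translation invariance and (P1) are immediate. For (P2), take $u=0$. Each element $(e,e',0,0)$ is reached by moving $p$ from $0$ to $-4k$ and back, with at most $4k$ lamp changes. Since $\mathcal P_n(0)$ is nonempty, nonemptiness of the other families will follow from (P4).

### 2.2. Proof of (P3)

Let $u$ be $n$-admissible with $\pi_n(u)=\varepsilon_1+\dots+\varepsilon_j$. For each $i\le j$, choose $a_i\in J$ and $\xi_i$ with $\alpha_{i,a_i}(\xi_i)\ne0$. By Lemma 4, there is $e_0\in L_{I_0}$ with $\lambda_{n,i,a_i}(e_0)=\xi_i$ for all $i\le j$. Define
$$\bar u(e')=\mathop{\mathbb E}_{e_1\in L_{I_1}}u(e_0+e_1,e').$$

The characters $\chi_{n,i,a_i}$ of $L_I$ are nontrivial, and they are pairwise distinct because the numbers $d(n,i,0)$ are distinct. By (2), the Fourier coefficient of $\bar u$ at each of them has absolute value at least $\mu_n$. Bessel's inequality gives
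$$j\mu_n^2\le\operatorname{Var}(\bar u)\le\tfrac14(\max\bar u-\min\bar u)^2\le\tfrac14(\max u-\min u)^2 .$$
Thus $\max u-\min u\ge2\mu_n\sqrt j\ge k_n\sqrt j$. Left translation preserves differences of $v$-coordinates, so (P3) follows.

### 2.3. Proof of (P4)

Put $c_n=|x_n-y_n|\in\{0,1\}$ and $i_n=\max(x_n,y_n,1)$. The parities defining $\mathcal P_n(x_n)$ and $\mathcal P_n(y_n)$ then differ by $c_n\varepsilon_{i_n}$.

For $q\in\mathbb Z$, let $a_n(q)$ be the unique multiple of $k_n$ with
$$a_n(q)+2k_n\le q<a_n(q)+3k_n.$$
Given $f\in L$, say that *level $n$ fires at $q$* if
$$\lambda_{n,i_n,a_n(q)}(f)=(1,\dots,1).$$
This condition and the character $\chi_{n,i_n,a_n(q)}$ read only positions in
$$R_n(q)=(q-3k_n,\ q-3k_n/2].$$
For fixed $q$, the intervals $R_n(q)$ are pairwise disjoint by (1), and they lie to the left of $q$.

Define
$$\eta(f,g,q)=\begin{cases}c_n\,\chi_{n,i_n,a_n(q)}(g)&\text{if $n$ is the least level that fires at $q$ for $f$},\\[2pt]0&\text{if no level fires at $q$ for $f$},\end{cases}$$
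and
$$h(f,g,p)=\sum_{q<p}\eta(f,g,q),\qquad\Phi(f,g,p,v)=\big(f,g,p,\ v+h(f,g,p)\big).$$
The sum is finite, because no level fires to the left of the support of $f$.

Changing $(f(p),g(p))$ does not change $h(f,g,p)$, and changing $p$ by $1$ changes it by at most $1$. Hence $\Phi$ is $2$-Lipschitz. Its inverse is the shear by $-h$, which is $2$-Lipschitz for the same reason.

**Lemma 5.** *Fix $n$ and $(f,g,p)$. The function*
$$u(e,e')=h(f+\tau^pe,\ g+\tau^pe',\ p)\qquad(e,e'\in L_I)$$
*is $n$-admissible, and $\pi_n(u)=c_n\varepsilon_{i_n}$.*

*Proof.* Write $k=k_n$, and fix $1\le i\le n$ and $a\in J$. We compute $\hat u_{i,a}$ term by term in the sum defining $h$.

*Averaging over $e'$.* Fix $e$ and $q<p$. Suppose $\ell$ is the least level that fires at $q$ for $f+\tau^pe$. As a function of $e'$, the term indexed by $q$ is
$$c_\ell\,\chi_{\ell,i_\ell,a_\ell(q)}(g)\ \chi_{\ell,i_\ell,a_\ell(q)-p}(e').$$
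The last factor is the character of $L_I$ associated with the set
$$\{a_\ell(q)-p,\ \ a_\ell(q)-p+d(\ell,i_\ell,0)\}\cap I.$$
It is orthogonal to $\chi_{n,i,a}$ unless this set equals $\{a,a+d(n,i,0)\}$. Since the numbers $d(\cdot,\cdot,0)$ are distinct, equality holds exactly when
$$\ell=n,\qquad i=i_n,\qquad a_n(q)=p+a.$$

Thus $\hat u_{i,a}=0$ unless $i=i_n$ and $a$ is the unique element of $J$ with $k\mid p+a$. Assume from now on that $(i,a)$ is this pair. The integers $q$ with $a_n(q)=p+a$ form the interval
$$Q=[p+a+2k,\ p+a+3k)\subseteq[p-2k,\ p).$$
So all $k$ of them occur in the sum defining $h$.

*Averaging over $e_1$.* Write $e=e_0+e_1$, and let $q\in Q$. Level $n$ fires at $q$ for $f+\tau^pe$ if and only if
$$\lambda_{n,i,a}(e_0)=\xi,\qquad\text{where }\xi=(1,\dots,1)+\lambda_{n,i,p+a}(f).$$
This condition involves neither $e_1$ nor $q$.

For $\ell<n$ we have $3k_\ell\le k/2$, so $R_\ell(q)\subseteq p+I_1$. When $e_1$ is uniformly distributed, so is the restriction of $f+\tau^pe$ to $p+I_1$. By Lemma 4, level $\ell$ therefore fires at $q$ with probability $2^{-\ell-1}$. These events are independent for $\ell=1,\dots,n-1$, because the intervals $R_\ell(q)$ are disjoint. The probability that none of them occurs is $\mu_n/k$, whatever $e_0$ is.

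Summing over the $k$ elements of $Q$ gives
$$\hat u_{i,a}(e_0)=\mu_n\,c_n\,\chi_{n,i,p+a}(g)\cdot\mathbf 1\big[\lambda_{n,i,a}(e_0)=\xi\big].$$
So (2) holds with $\alpha_{i,a}=\pm c_n\mathbf 1_{\{\xi\}}$ for this one pair $(i,a)$, and with $\alpha_{i,a}=0$ for all other pairs. ∎

Now let $b=(f,g,p,v)$, and let $u$ be the function in Lemma 5. For every $n$-admissible $w$,
$$\Phi(bP_w)=bP_{w+u},\qquad\Phi^{-1}(bP_w)=bP_{w-u}.$$
Both operations change the parity by $c_n\varepsilon_{i_n}$. Hence $\Phi$ maps $\mathcal P_n(x_n)$ into $\mathcal P_n(y_n)$, and $\Phi^{-1}$ maps $\mathcal P_n(y_n)$ into $\mathcal P_n(x_n)$. This proves (P4) and completes the proof of Proposition 3. ∎

## 3. The groups

### 3.1. Construction

Put $V_n=(nk_n)^2\,4^{nk_n}$ and $M_n=2^{V_n}$. Recursively define
$$T_n=V_n\Big(M_n\,2^{M_n}\prod_{\ell<n}(2m_\ell)^{(M_n+1)^2}\Big)^4,\qquad m_n=\text{the least power of $2$ exceeding }nT_n. \tag{3}$$
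Let
$$D_n=\langle\sigma_n,\rho_n\mid\sigma_n^2=\rho_n^2=(\sigma_n\rho_n)^{m_n}=1\rangle$$
be the dihedral group of order $2m_n$.

Let $A$ be the abelian group of finite subsets of $B$ under symmetric difference, written $+$. The group $B$ acts on $A$ by left translation. For $x\in X$, define the set of *allowed pairs of level $n$* by
$$\Omega_n(x)=\{(E_1,E_2)\in A\times A:\ E_1+E_2\in\mathcal P_n(x_n)\}.$$
The two members of an allowed pair are distinct. These pairs play the role of Salo's configurations with two marked points.

For $E\in A$, define $\beta_E\in\prod_nD_n^{\Omega_n(x)}$ by
$$\beta_E(n;E_1,E_2)=\begin{cases}\sigma_n&\text{if }E=E_1,\\ \rho_n&\text{if }E=E_2,\\ 1&\text{otherwise.}\end{cases}$$
Let $N_x$ be the subgroup generated by all the $\beta_E$.

The group $A\rtimes B$ acts on the set $A$ by $(F,b)\cdot E=F+bE$. This action preserves each $\Omega_n(x)$, since $\mathcal P_n(x_n)$ is translation invariant. Permuting coordinates therefore gives an action of $A\rtimes B$ on $N_x$ by automorphisms, with $(F,b)\cdot\beta_E=\beta_{F+bE}$. In particular, $B$ acts on $H_x=N_x\rtimes A$. Define
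$$K_x=H_x^4\rtimes B,$$
where $B$ acts diagonally.

Mark $K_x$ by the five generators of $B$ and, in each of the four factors $H_x$, by the two elements $\{1_B\}\in A$ and $\beta_\varnothing\in N_x$. These $13$ elements generate $K_x$. Indeed, the $B$-conjugates of $\{1_B\}$ generate $A$, and the $A$-conjugates of $\beta_\varnothing$ generate $N_x$.

Write elements of $K_x$ as $\big((\nu_s,F_s)_{s=1}^4,\ b\big)$. Right multiplication by a generator or its inverse makes one of the following moves:

* **(M1)** move $b$ to an adjacent vertex of the Cayley graph of $B$;
* **(M2)** for one $s$, replace $F_s$ by $F_s+\{b\}$;
* **(M3)** for one $s$, replace $\nu_s$ by $\nu_s\beta_{F_s}$.

### 3.2. Basic properties

**Lemma 6.** *Let $\mathcal E\subset A$ have at most $M$ elements. Suppose that $\mathcal E\times\mathcal E$ contains no allowed pair of any level $\ell\ge n$. Then $\langle\beta_E:E\in\mathcal E\rangle$ is a $2$-group of order at most*
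$$2^M\prod_{\ell<n}(2m_\ell)^{(M+1)^2}.$$

*Proof.* At each coordinate of level at least $n$, at most one of these generators is nontrivial. So their projections to the product of all these levels commute and have order at most $2$. They generate a $2$-group of order at most $2^M$.

At a coordinate of level $\ell<n$, the values of the generators are determined by which one, if any, takes the value $\sigma_\ell$, and which one, if any, takes the value $\rho_\ell$. There are at most $(M+1)^2$ possibilities. So the projection of the group to level $\ell$ embeds in $D_\ell^{(M+1)^2}$. ∎

**Lemma 7.** *The group $K_x$ is solvable of derived length at most $5$, and has a normal locally finite $2$-subgroup with quotient $\mathbb Z^2$. The family $(K_x)_{x\in X}$ is continuous.*

*Proof.* The groups $N_x$ and $B$ are metabelian, and $A$ is abelian. This bounds the derived length.

By (P1), any finite $\mathcal E\subset A$ satisfies the hypothesis of Lemma 6 for large $n$. Hence $N_x$ is a locally finite $2$-group. Such groups are closed under extensions. So the kernel $H_x^4\rtimes(L\times L)$ of the homomorphism $(p,v):K_x\to\mathbb Z^2$ is also one.

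For continuity, evaluate a fixed word using (M1)–(M3). The resulting $b$ and $F_s$ do not depend on $x$. Each $\nu_s$ is a product $\beta_{E_1}\cdots\beta_{E_t}$, where the list $E_1,\dots,E_t$ does not depend on $x$. Whether this product is trivial at level $n$ depends only on $x_n$.

By (P1), for all $n$ beyond a bound independent of $x$, no allowed pair of level $n$ has both members in the list. On the other hand, every $E\in A$ belongs to some allowed pair of level $n$, since $\mathcal P_n(x_n)\ne\varnothing$. For such $n$, the product is therefore trivial at level $n$ exactly when every set occurs an even number of times in the list. This condition does not involve $x$. So triviality of the word depends on only finitely many coordinates of $x$. ∎

**Proposition 8.** *If $x\sim y$, then $K_x$ and $K_y$ are bi-Lipschitz equivalent.*

*Proof.* We can pass from $x$ to $y$ within $X$ in finitely many steps, each changing every coordinate by at most $1$. So assume $|x_n-y_n|\le1$ for all $n$, and take $\Phi$ from (P4).

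The map $E\mapsto\Phi(E)$ is an automorphism of $A$, and it induces bijections $\Omega_n(x)\to\Omega_n(y)$. Relabelling coordinates gives an isomorphism $\Phi_*:N_x\to N_y$ with $\Phi_*(\beta_E)=\beta_{\Phi(E)}$. Consider the bijection $K_x\to K_y$ given by
$$\big((\nu_s,F_s)_s,\ b\big)\longmapsto\big((\Phi_*\nu_s,\Phi(F_s))_s,\ \Phi(b)\big).$$
It takes a move (M2) or (M3) to a single move of the same type. It takes a move (M1) to at most two moves (M1). The same holds for its inverse, so it is $2$-bi-Lipschitz. ∎

## 4. An obstruction to regular maps

A subset of a metric space is *$r$-connected* if any two of its points are joined by a finite sequence in the subset with consecutive distances at most $r$.

**Lemma 9.** *Let $y\in X$, and let $r,n$ be positive integers with $3r\le k_n\sqrt{y_n}$. Then $K_y$ has a colouring with four colours in which every monochromatic $r$-connected set has at most $T_n$ elements.*

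*Proof.* Colour an element whose $B$-coordinate is $(f,g,p,v)$ by
$$\big(\lfloor p/r\rfloor\bmod2,\ \ \lfloor v/r\rfloor\bmod2\big).$$
Let $Z$ be a nonempty monochromatic $r$-connected set. The functions $p$ and $v$ are $1$-Lipschitz, so $\lfloor p/r\rfloor$ and $\lfloor v/r\rfloor$ are constant on $Z$.

Fix a point $\big((\nu^0_s,F^0_s)_s,\ (f^0,g^0,p^0,v^0)\big)$ of $Z$. Every point of $Z$ is reached from it by a path in the Cayley graph that stays within distance $r$ of $Z$. Along all such paths, $p$ and $v$ stay in fixed intervals $U$ and $U'$, each with $3r$ elements. Consequently the $B$-coordinate stays in
$$Y=\{(f,g,p,v):\ p\in U,\ v\in U',\ (f,g)=(f^0,g^0)\text{ outside }U\}.$$
Since $3r\le nk_n$, we have $|Y|=(3r)^24^{3r}\le V_n$.

The set $Y$ contains no member of $\mathcal P_\ell(y_\ell)$ for any $\ell\ge n$:

* For $\ell=n$, this follows from (P3), since $v$-coordinates in $Y$ differ by less than $3r\le k_n\sqrt{y_n}$.
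* For $\ell>n$, it follows from (P1), since $|U|\le nk_n<4k_\ell$.

By (M2), along our paths $F_s$ stays in
$$\mathcal E_s=\{F_s^0+E:\ E\subseteq Y\},$$
which has at most $M_n$ elements. The sum of two members of $\mathcal E_s$ is a subset of $Y$. Hence $\mathcal E_s\times\mathcal E_s$ contains no allowed pair of level at least $n$.

By (M3), $\nu_s$ stays in the coset $\nu_s^0\langle\beta_E:E\in\mathcal E_s\rangle$, whose size is bounded by Lemma 6 with $M=M_n$. Multiplying the bounds for $b$, the four sets $F_s$ and the four elements $\nu_s$ gives $|Z|\le T_n$. ∎

**Lemma 10.** *If $x_n=0$, then every colouring of $K_x$ with four colours has a monochromatic $100k_n$-connected set with at least $m_n$ elements.*

*Proof.* By (P2), choose $P=\{b_1,\dots,b_q\}\in\mathcal P_n(0)$ in the ball of radius $12k_n$. In each of the four factors, the element $\{b_i\}=b_i\{1_B\}b_i^{-1}$ has word length at most $24k_n+1\le25k_n$ in $K_x$.

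Consider the infinite word over $H_x$ obtained by repeating the block
$$\beta_\varnothing\,\{b_1\}\,\{b_2\}\cdots\{b_q\}.$$
For $t\ge1$ and $0\le i\le q$, the prefix ending $i$ letters after the $t$-th occurrence of $\beta_\varnothing$ evaluates to
$$\Big(\underbrace{\beta_\varnothing\beta_P\beta_\varnothing\cdots}_{t\text{ factors}},\ \ (t-1)P+\{b_1,\dots,b_i\}\Big),$$
where $(t-1)P$ denotes a multiple in the group $A$.

At the coordinate $(n;\varnothing,P)$, the first entry is the alternating product $\sigma_n\rho_n\sigma_n\cdots$ of length $t$. These products are distinct for $1\le t\le m_n$. For fixed $t$, the second entry determines $i$. So the values $\gamma_1,\dots,\gamma_{m_n}\in H_x$ of the first $m_n$ nonempty prefixes are distinct.

The map
$$\{1,\dots,m_n\}^4\to K_x,\qquad(t_1,t_2,t_3,t_4)\mapsto\big((\gamma_{t_1},\gamma_{t_2},\gamma_{t_3},\gamma_{t_4}),\ 1_B\big)$$
is therefore injective. Points differing by at most $1$ in each coordinate have images at distance at most $4\cdot25k_n$. Pull back the colouring and apply the Hex theorem. A sequence joining opposite faces contains at least $m_n$ distinct points, and its image is the required set. ∎

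**Proposition 11.** *Suppose there is a $C$-regular map $\psi:K_x\to K_y$, where $C$ is a positive integer. Then, for every $n$,*
$$x_n=0\ \Longrightarrow\ y_n<(300C)^2.$$

*Proof.* Suppose $x_n=0$ and $y_n\ge(300C)^2$. Then $n\ge y_n\ge C$, and $r=100Ck_n$ satisfies $3r\le k_n\sqrt{y_n}$.

Colour $K_y$ as in Lemma 9, and pull the colouring back by $\psi$. Lemma 10 gives a monochromatic $100k_n$-connected set $Z\subset K_x$ with $|Z|\ge m_n$. Its image is monochromatic and $r$-connected. By (3),
$$|\psi(Z)|\ge m_n/C\ge m_n/n>T_n,$$
contradicting Lemma 9. ∎

## 5. Proof of Theorem 1

Proposition 11 controls only the coordinates at which $x$ vanishes. We therefore replace each coordinate by the list of its distances to all its possible values, as in the Fréchet–Kuratowski embedding.

List the pairs $(\ell,j)$ with $\ell\ge1$ and $0\le j\le\ell$ in lexicographic order as $(\ell_n,j_n)_{n\ge1}$. Then $\ell_n\le n$. For $z\in X$, define $z^*\in X$ by
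$$z_n^*=|z_{\ell_n}-j_n|,$$
and put $G_z=K_{z^*}$. The map $z\mapsto z^*$ is continuous, so Lemma 7 gives the continuity and the algebraic properties in Theorem 1.

**(1) ⇒ (2).** We have $\sup_n|z_n^*-(z')_n^*|\le\sup_\ell|z_\ell-z'_\ell|$. Apply Proposition 8.

**(2) ⇒ (3) ⇒ (4).** These are immediate.

**(4) ⇒ (1).** Suppose there is a $C$-regular map $G_z\to G_{z'}$. Given $\ell$, choose $n$ with $(\ell_n,j_n)=(\ell,z_\ell)$. Then $z_n^*=0$, so Proposition 11 gives
$$|z'_\ell-z_\ell|=(z')_n^*<(300C)^2.$$
The bound does not depend on $\ell$, so $z\sim z'$. ∎

**Remark.** There are only countably many finitely generated metabelian groups [H], so Theorem 1 cannot hold in derived length $2$. The argument leaves derived lengths $3$ and $4$ open.
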